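\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\supp}{\operatorname{supp}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{rem1}{Remark 1}
\numberwithin{equation}{section}

\begin{document}

\title{Virtual poly-freeness of two-dimensional Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a two-dimensional Artin group is virtually normally poly-free whenever its defining graph has no triangle labelled $(2,3,6)$. This answers a question of Bestvina for, among others, all two-dimensional Artin groups of hyperbolic type, and it implies the Farrell--Jones Conjecture for these groups. It also settles the triangle Artin groups $(2,3,2k+1)$ left open by Wu and Ye, so that every Artin group on three generators is virtually poly-free.
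\end{abstract}

\maketitle

\section*{Introduction}

Bestvina asked whether every Artin group is virtually poly-free, see \cite[Question 2]{Be99} and the discussion following it. Here a group is \emph{poly-free} if it has a finite subnormal series whose factors are free groups of arbitrary rank, and \emph{normally poly-free} if the terms of the series can be chosen normal in the whole group. The answer is positive for several spherical and affine types \cite{Br73,LR26}, for right-angled Artin groups (see \cite{HS07}), for even Artin groups of FC-type \cite{BMP19} and for large even Artin groups \cite{BG20}. Wu \cite{Wu22} reduced the question for even Artin groups to their cliques, and also treated trees. The proofs for even Artin groups use retractions onto parabolic subgroups, which are in general not available once odd labels occur.

An Artin group $A_\Gamma$ is \emph{two-dimensional} if $\frac1p+\frac1q+\frac1r\le 1$ for every triangle of $\Gamma$ with labels $p,q,r$. Our main result is the following.

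\begin{thmA}
Let $A_\Gamma$ be a two-dimensional Artin group such that no triangle of $\Gamma$ has labels $(2,3,6)$. Then $A_\Gamma$ is virtually normally poly-free. In particular this holds for every two-dimensional Artin group of hyperbolic type, that is, one whose Coxeter group is hyperbolic.
\end{thmA}

There is no restriction on the number of generators, on the size of the cliques or on the parity of the labels. The closest earlier results are due to Jankiewicz--Schreve \cite{JS23} and Wu--Ye \cite{WY23}, and rest on splittings as graphs of free groups such as those of \cite{Ja22}. Wu and Ye proved that a triangle Artin group is virtually poly-free unless possibly its labels are $(2,3,2k+1)$ with $k\ge3$. They also showed that these remaining groups do not split as graphs of free groups. Theorem A applies to all of them, starting with $(2,3,7)$.

\begin{thmB}
Every Artin group on at most three generators is virtually poly-free.
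\end{thmB}

We write FJCw for the $K$- and $L$-theoretic Farrell--Jones Conjecture with finite wreath products and coefficients in additive categories. It holds for normally poly-free groups by a theorem of Br\"uck, Kielak and Wu \cite{BKW21}, so we obtain the following.

\begin{thmC}
The Artin groups in Theorem A satisfy FJCw.
\end{thmC}

\begin{rem1}
Theorem A falls short of all two-dimensional Artin groups. The triangle group $(2,3,6)$ itself is covered by \cite{WY23}, but we are not able to treat all graphs containing it: Lemma \ref{lem-many} and Proposition \ref{prop-forest} both depend on its absence.
\end{rem1}

Our proof does not use a splitting of $A_\Gamma$. We map the pure Artin group to the right-angled Artin group whose generators are the walls of the Coxeter group, two of them commuting when the walls cross. After a refinement this gives a virtually normally poly-free quotient $A_\Gamma/N$ in which every two-generator parabolic subgroup embeds (Section \ref{sec-quot}). We then prove that $N$ is free, by a Morse argument in the spirit of Bestvina--Brady \cite{BB97} on the quotient of the Deligne complex by $N$ (Section \ref{sec-main}). The height function is essentially syllable length in the right-angled Artin group, so the descending directions at any point are pairwise crossing walls, and there are few such configurations (Section \ref{sec-walls}). Most of the work concerns triangles labelled $(2,3,m)$ and squares labelled $(2,3,2,3)$, near which the height function has to be corrected.

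\section{Basics about Artin groups}

Let $\Gamma$ be a finite simplicial graph with vertex set $S$ and edge labels $m_{st}\ge2$, and put $m_{st}=\infty$ if $s\neq t$ are not adjacent. The Artin group $A=A_\Gamma$ is generated by $S$, with a relation $sts\cdots=tst\cdots$ having $m_{st}$ letters on each side for every edge $st$. Adding the relations $s^2=1$ gives the Coxeter group $W$. We write $g\mapsto\bar g$ for the quotient map and $P$ for its kernel. For an edge $st$, the subgroups $A_{st}$ and $W_{st}$ generated by $s,t$ are the Artin and Coxeter groups of that edge \cite{Va83,Da08}. The group $A_{st}$ is normally poly-free \cite[Lemma 3.4]{Wu22}. Normal poly-freeness passes to subgroups and to finite direct products.

\emph{From now on $\Gamma$ satisfies the hypothesis of Theorem A.} We will use two consequences without further comment.
\begin{itemize}
\item If $m_{st}=m_{su}=2$ and $t\ne u$, then $m_{tu}=\infty$.
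\item If a triangle has labels $2$ and $3$, then its third label is at least $7$.
\end{itemize}

The group $W$ acts on the real vector space with basis $\{\alpha_s\}_{s\in S}$, preserving the form given by $B(\alpha_s,\alpha_s)=1$ and $B(\alpha_s,\alpha_t)=-\cos(\pi/m_{st})$. A bounded set contains only finitely many roots \cite[Section 2]{HLR14}, and the nonzero coefficients of a positive root are at least $1$ \cite{Br98}. A \emph{wall} is a reflection of $W$, which we often specify by a root. Two distinct walls \emph{cross} if their product has finite order. For roots $\alpha,\beta$ this happens exactly when $|B(\alpha,\beta)|<1$ \cite[Section 4.5]{BB05}.

For an edge $st$ let $O_{st}$ be the set of the $m_{st}$ walls in $W_{st}$. A \emph{pencil} with label $m_{st}$ is a conjugate of $O_{st}$. It consists of all walls whose roots lie in a certain plane. Finite subgroups of $W$ are conjugate into finite standard parabolic subgroups, which here have rank at most two. Hence two crossing walls lie in exactly one pencil. Moreover $W_{st}$ fixes just one point of the Davis complex \cite{Da08}, so
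\begin{equation}\label{eq-normalizer}
wO_{st}w^{-1}=O_{pq}\quad\Longrightarrow\quad \{p,q\}=\{s,t\}\text{ and }w\in W_{st}.
\end{equation}
We call a pencil \emph{big} if its label is at least $7$.

\section{Crossing walls}\label{sec-walls}

In this section we describe the walls that cross several walls of one pencil. Fix $O=O_{st}$ with label $m\ge3$ and put $\theta=\pi/m$. The walls of $O$ appear as $m$ lines in the Euclidean plane spanned by $\alpha_s,\alpha_t$. They cut it into $2m$ sectors, one for each element of $W_{st}$. We number the rays cyclically by $\BZ/2m$ and the lines by $\BZ/m$, so that ray $j$ lies on line $j$.

For a root $\beta$ outside this plane, let $\hat\beta$ be the orthogonal projection of $-\beta$ to the plane. Then $\beta$ crosses exactly the lines at distance less than $1$ from $\hat\beta$. In particular,
\begin{equation}\label{eq-k}
\beta\text{ crosses $k$ walls of }O\quad\Longrightarrow\quad |\hat\beta|\sin\tfrac{(k-1)\theta}{2}<1 .
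\end{equation}
For $u\in S\setminus\{s,t\}$ the vector $\hat\alpha_u$ lies in the closed sector of the identity. Its length $\ell_u$ satisfies
$$\ell_u^2\sin^2\theta=x^2+y^2+2xy\cos\theta,\qquad x=\cos(\pi/m_{us}),\quad y=\cos(\pi/m_{ut}).$$
Put $\ell=1/(2\sin\theta)$. Then $\ell_u=\ell$ if $\{m_{us},m_{ut}\}=\{2,3\}$, and $\ell_u\ge\sqrt2\,\ell$ otherwise.

\begin{lem}\label{lem-generator}
Suppose $u\in S\setminus\{s,t\}$ crosses a wall of $O$ other than $s,t$. Then, up to exchanging $s$ and $t$, we have $m_{us}=2$ and $m_{ut}<\infty$. If moreover $m\ge4$ and $s$ is line $0$, then $u$ crosses exactly the lines $-1,0,1$ when $m_{ut}\ge4$, and exactly the lines $-2,\dots,2$ when $m_{ut}=3$.
\end{lem}

\begin{proof}
The wall has a root $p\alpha_s+q\alpha_t$ with $p,q\ge1$, and $px+qy<1$. Each of $x,y$ is $0$ or at least $1/2$, so we may assume $x=0$ and $y<1$. The distance from $\hat\alpha_u$ to line $j$ is then $y|\sin j\theta|/\sin\theta$. The claim follows, since $m\ge7$ if $m_{ut}=3$.
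\end{proof}

Let $m\ge4$. A \emph{side} of $O$ is a wall $w\alpha_u$ with $w\in W_{st}$ and $u$ as in Lemma \ref{lem-generator}. It is \emph{long} if $\{m_{us},m_{ut}\}=\{2,3\}$. The vector $w\hat\alpha_u$ lies on one of the two rays bounding the sector of $w$, and we call this ray the \emph{centre} of the side. A side with centre $c$ crosses no lines other than $c-2,\dots,c+2$. These notions carry over to all pencils by conjugation.

\begin{lem}\label{lem-two}
Let $pq$ and $uv$ be distinct edges of $\Gamma$.
\begin{enumerate}
\item[(a)] If they are disjoint, no wall of $O_{pq}\setminus S$ crosses a wall of $O_{uv}\setminus S$.
\item[(b)] If both labels are at least $4$, a set of pairwise crossing walls cannot contain three walls of $O_{pq}$ and three walls of $O_{uv}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The two positive roots have coefficients at least $1$, and each of $u,v$ fails to commute with one of $p,q$. Hence their product is at most $-1$.

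(b) By (a) we may assume $v=q$. Let the labels be $m,m'$, and put $\theta=\pi/m$, $\theta'=\pi/m'$. The walls other than $q$ in the two pencils have roots
$$\beta_i=-\cos(i\theta)\alpha_q+\sin(i\theta)e,\qquad \beta'_j=-\cos(j\theta')\alpha_q+\sin(j\theta')e',$$
where $0<i<m$, $0<j<m'$ and $e,e'$ are unit vectors orthogonal to $\alpha_q$. Since $B(\beta_1,\beta_1')=B(\alpha_p,\alpha_u)\le0$, we have $B(e,e')\le-\cot\theta\cot\theta'$. For $2\le i\le m-2$ and $2\le j\le m'-2$ this gives
$$B(\beta_i,\beta'_j)\le\cos2\theta\cos2\theta'-4\cos^2\theta\cos^2\theta'=1-2\cos^2\theta-2\cos^2\theta'\le-1 .$$
By symmetry we may thus assume that the three walls of $O_{pq}$ are $p,q,qpq$. By Lemma \ref{lem-generator}, the walls of $O_{uq}$ crossed by $p$ are exactly $u$ and its two neighbours. Those crossed by $qpq$ are then $quq$ and its two neighbours. These two triples differ, a contradiction.
\end{proof}

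\begin{lem}\label{lem-sides}
If two sides of a big pencil cross, then their centres are at distance $1$, $2$ or $4$ in $\BZ/2m$.
\end{lem}

\begin{proof}
Let $\beta=w\alpha_u$ and $\beta'=w'\alpha_v$ have centres at distance $d\le m$. For fixed $u,v$, the number $B(\beta,\beta')-\ell_u\ell_v\cos d\theta$ does not depend on $w,w'$. If $d$ is even, then $u$ and $v$ commute with the same one of $s,t$. For $u\ne v$ we get $B(\beta,\beta')\le B(\alpha_u,\alpha_v)=-1$. For $u=v$ the two sides coincide if $d=0$, while for $d\ge6$
$$B(\beta,\beta')\le1-\ell^2(1-\cos6\theta)=1-\frac{\sin^23\theta}{2\sin^2\theta}\le-1 .$$
If $d$ is odd, then $u$ and $v$ commute with different ones of $s,t$, so $m_{uv}\ne2$. For $d\ge3$ we get $B(\beta,\beta')\le-\frac12-\ell^2(\cos\theta-\cos3\theta)=-\frac12-\cos\theta<-1$.
\end{proof}

\begin{lem}\label{lem-many}
Let $O=O_{st}$ have label $m$.
\begin{enumerate}
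\item[(a)] If $m\ge5$, only finitely many walls cross two walls of $O$.
\item[(b)] If $m\ge7$, a root crossing three walls of $O$ involves at most one simple root besides $\alpha_s,\alpha_t$.
\item[(c)] If $m\ge7$, a wall outside $O$ crossing four walls of $O$ is a long side.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\beta=\sum c_u\alpha_u$ be a positive root. Expanding the square of its component orthogonal to the plane gives
\begin{equation}\label{eq-proj}
|\hat\beta|^2\ge1+\sum_u c_u^2(\ell_u^2-1)+2\sum_{\{u,v\}}c_uc_v\Big(\cos\frac{\pi}{m_{uv}}+\ell_u\ell_v\cos\theta\Big),
\end{equation}
where $u\ne v$ range over $S\setminus\{s,t\}$. For $m\ge5$ the edge $st$ lies in no spherical or Euclidean triangle, so every $\ell_u>1$. Thus a bound on $|\hat\beta|$ bounds $\beta$, and (a) follows from \eqref{eq-k}.

(b) Suppose $c_u,c_v\ge1$. If $\ell_u=\ell_v=\ell$, then $m_{uv}\ge7$, and \eqref{eq-proj} gives
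$$|\hat\beta|^2\ge(2+2\cos\theta)\ell^2+\tfrac45=4\ell^2-\tfrac1{2+2\cos\theta}+\tfrac45>4\ell^2.$$
Otherwise it gives $|\hat\beta|^2\ge5\ell^2-1>4\ell^2$. In both cases $|\hat\beta|\sin\theta>1$, contrary to \eqref{eq-k}.

(c) By (b), $\beta$ involves exactly one further simple root $\alpha_u$, with coefficient $c\ge1$. We have $\sin(3\theta/2)/\sin\theta>\sqrt2$ for $m\ge7$. So \eqref{eq-k} and $|\hat\beta|\ge\ell_u$ force $\ell_u=\ell$, say $m_{us}=2$ and $m_{ut}=3$.

We claim that a positive root of $\langle s,t,u\rangle$ with $c>0$ which is not a side has $c\ge2\cos\theta$, and that for $m=7$ it either has $c\ge4\cos^2\theta-1$ or lies in the $W_{st}$-orbit of $ut\alpha_s$. We use induction on the depth of the root $\beta$, which we may take minimal in its $W_{st}$-orbit. Then $B(\beta,\alpha_u)>0$, and $\gamma=u\beta$ is a positive root of smaller depth. There are three cases.
\begin{itemize}
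\item If $\gamma$ is line $j$ of $O$, where $s$ is line $0$, then $c=|\sin j\theta|/\sin\theta$. For $j=\pm1$ the root $\beta$ is a side. For $j=\pm2$ it lies in the orbit of $ut\alpha_s$ and $c=2\cos\theta$. For the other $j\ne0$ we have $c\ge4\cos^2\theta-1>2\cos\theta$.
\item If $\gamma$ is a side, its centre is at an even distance $d$ from that of $u$, and $c=\sin^2(d\theta/2)/\sin^2\theta-1$. Hence $d\ge4$ and $c\ge4\cos^2\theta-1$.
\item Otherwise $c\ge2\cos\theta+2B(\beta,\alpha_u)$ by induction. For $m=7$ a positive product of two roots of $\langle s,t,u\rangle$ is at least $\cos3\theta$, and $2\cos\theta+2\cos3\theta=4\cos^2\theta-1$.
\end{itemize}
This proves the claim. If $c\ge2\cos\theta$, then \eqref{eq-proj} gives $|\hat\beta|\ge\cos2\theta/\sin\theta$. The quantity $\cos2\theta\sin(3\theta/2)/\sin\theta$ increases with $m$ and exceeds $1.02$ for $m=8$, so \eqref{eq-k} settles $m\ge8$. Let $m=7$. If $c\ge4\cos^2\theta-1>2.24$, then $|\hat\beta|^2>2.64$, while $\sin^2(3\theta/2)>0.388$, and \eqref{eq-k} applies again. Finally $ut\alpha_s$ is orthogonal to $ut\alpha_u=\alpha_t$, so its projection lies on a line. If it crossed four lines, it would cross five by symmetry. But its projection has length at least $\cos2\theta/\sin\theta>1/\sin2\theta$.
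\end{proof}

\begin{cor}\label{cor-clique}
Let $E$ be a set of pairwise crossing walls containing at least four walls of a big pencil $O$. Then $E\setminus O$ consists of at most two long sides. If there are two, they lie in a big pencil and $|E\cap O|=4$. No pencil other than $O$ contains three walls of $E$.
\end{cor}

\begin{proof}
Two long sides with centres at distance $2$ or $4$ cross at most three common lines. So by Lemmas \ref{lem-sides} and \ref{lem-many}, $E\setminus O$ consists of long sides with pairwise adjacent centres. There are at most two of them, and two such sides cross exactly four common lines. Up to conjugation they are generators $u,v$ with $m_{us}=m_{vt}=2$ and $m_{ut}=m_{vs}=3$. Their pencil $O_{uv}$ is big and disjoint from $O$. The last assertion follows, as two pencils share at most one wall.
\end{proof}

\section{A virtually poly-free quotient}\label{sec-quot}

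Take a symbol $x_r$ for each wall $r$. For a pencil $O$ with walls $r_i$ $(i\in\BZ/m)$ in cyclic order, consider the relations
\begin{equation}\label{eq-rel}
x_{r_{i+1}}x_{r_{i+2}}\cdots x_{r_{i+m}}=x_{r_{i+m}}\cdots x_{r_{i+2}}x_{r_{i+1}}\qquad(i\in\BZ/m).
\end{equation}
Let $V_O$ be the group on $\{x_r\}_{r\in O}$ with these relations, and let $V$ be the group on all $x_r$ with the relations of all pencils. (It is a quotient of the pure virtual Artin group of \cite{BPT23}.) Killing the other generators retracts $V$ onto $V_O$. The group $W$ acts on $V$ by conjugating walls, and $s\mapsto x_ss$ defines a homomorphism
$$A\to V\rtimes W,\qquad g\mapsto x(g)\,\bar g .$$
Thus $x(gs^k)=x(g)x_r^k$ with $r=\bar gs\bar g^{-1}$. Note that $x(P)$ lies in the normal closure of the squares $x_r^2$.

Let $\CA$ be the right-angled Artin group on the $x_r$ in which $x_r$ and $x_{r'}$ commute when $r$ and $r'$ cross. It is a quotient of $V$, and we write $\xi(g)$ for the image of $x(g)$ in $\CA$.

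By Haglund--Wise \cite{HW10}, $W$ has a normal subgroup $W_0$ of finite index which embeds in a finitely generated right-angled Artin group. In particular $W_0$ is torsion-free and normally poly-free \cite{HS07,Wu22}. We are free to shrink $W_0$. The next lemma uses the familiar colouring of walls, as in \cite{DJ99}.

\begin{lem}\label{lem-raag}
The group $\CA\rtimes W_0$ is normally poly-free.
\end{lem}

\begin{proof}
There are finitely many $W_0$-orbits of walls. Two walls in one orbit do not cross, since their product lies in $W_0$. Kill the generators one orbit at a time. At each step the group is a multiple HNN extension of the next one, with the killed generators as stable letters. So the kernel acts freely on the Bass--Serre tree and is free. All these kernels are $W_0$-invariant.
\end{proof}

The map $\xi$ is not injective on $A_{st}$ when $m_{st}\ge3$, and we now repair this. Let $O=O_{st}$ have label $m$. Choose a function $\delta\colon O\to A_{st}$ with $\delta(s)=s$ and $\delta(t)=t$ which sends any two neighbouring lines to elements satisfying the Artin relation of length $m$. For $m$ even we let $\delta$ alternate between $s$ and $t$. For $m$ odd we use the dual generators $\delta_i$ $(i\in\BZ/m)$ given by $\delta_1=s$ and $\delta_i\delta_{i+1}=st$, see \cite{BM00}. Define
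$$\omega\colon V_O\to A_{st}\wr W_{st}=A_{st}^{W_{st}}\rtimes W_{st},\qquad \omega(x_r)=\big(w\mapsto\delta(w^{-1}rw),\ r\big).$$
If $p=r_{i+1}$ and $q=r_{i+m}$, the $w$-coordinates of the two sides of \eqref{eq-rel} are the two alternating products of $\delta(w^{-1}pw)$ and $\delta(w^{-1}qw)$ of length $m$. The components in $W_{st}$ agree as well, so $\omega$ is a homomorphism.

Let $\rho_{st}(g)\in A_{st}$ be the coordinate at $w=1$ of the image of $x(g)$ under $V\to V_O\xrightarrow{\omega}A_{st}\wr W_{st}$. Since $x(P)$ maps into the base group, we have
\begin{equation}\label{eq-rho}
\rho_{st}(pg)=\rho_{st}(p)\rho_{st}(g)\quad(p\in P,\ g\in A),\qquad \rho_{st}(g)=g\quad(g\in A_{st}).
\end{equation}
This is a version of the retraction in \cite{BP23}.

\begin{prop}\label{prop-quot}
There is a normal subgroup $N$ of $A$, contained in $P$, such that $A/N$ is virtually normally poly-free and
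\begin{enumerate}
\item[(a)] $\xi(N)=1$;
\item[(b)] $N\cap A_{st}=1$ for every edge $st$;
\item[(c)] $\rho_{st}(N)=1$ for every edge $st$ with $m_{st}\ge5$.
\end{enumerate}
\end{prop}

\begin{proof}
It is enough to meet each of these finitely many requirements by the kernel of a homomorphism from a finite index subgroup of $A$ to a virtually normally poly-free group. Indeed, each such kernel has finitely many conjugates, and we let $N$ be the intersection of all of them. Let $A_0$ be the preimage of $W_0$ in $A$. The kernel of $A_0\to\CA\rtimes W_0$ lies in $P$, satisfies (a), and satisfies (b) for edges labelled $2$. Now fix $O=O_{st}$ with label $m\ge3$.

\textbf{The case $m=3,4$.} If a wall $r$ has the same image in $W/W_0$ as a wall $r^*\in O$, send $x_r$ to $\omega(x_{r^*})$. Send all other generators to $1$. To check the relations of a pencil $O'$, note that finite subgroups of $W$ embed in $W/W_0$. If $r^*$ is defined for at least two walls of $O'$, there are two possibilities. In the first, these walls are the reflections of a dihedral subgroup that maps isomorphically to $W_{st}$. As $m\le4$, the cyclic order is then preserved up to reversal, and the relations of $O'$ become those of $O$. In the second, $m=4$ and there are just two such walls, which commute. Then $\delta$ has the same constant value on their conjugacy class in $W_{st}$, so their images commute. We obtain a $W_0$-invariant homomorphism on $V$, hence a homomorphism $A_0\to A_{st}\wr W_{st}$. By \eqref{eq-rho} it is injective on $A_0\cap A_{st}$.

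\textbf{The case $m\ge5$.} Here (c) implies (b). By Lemma \ref{lem-many}(a) and residual finiteness of $W$, we may assume that the walls of $O$ and the walls crossing two walls of $O$ have distinct images in $W/W_0$. Let $\CO$ be the set of $W_0$-conjugates of $O$, on which $W_0$ acts freely by \eqref{eq-normalizer}, and let $X$ be their union. Then
\begin{equation}\label{eq-star}
\text{a wall of $X$ crossing two walls of some $O'\in\CO$ belongs to $O'$.}
\end{equation}
Let $V_X$ be the group on $\{x_r\}_{r\in X}$ with the relations \eqref{eq-rel} for the pencils in $\CO$, and with $[x_r,x_{r'}]=1$ for all crossing pairs whose pencil is not in $\CO$. The retraction $V\to V_O$ factors through $V_X$. Let $\CA_X\le\CA$ be generated by $\{x_r\}_{r\in X}$, and put $K=\ker(V_X\to\CA_X)$ and $K_{O'}=\ker(V_{O'}\to\BZ^{O'})$.

\emph{Claim.} $K$ is a free product of conjugates of the groups $K_{O'}$, with one factor for each coset of each $\BZ^{O'}$ in $\CA_X$, where $O'\in\CO$.

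Let $Y$ be the Cayley graph of $\CA_X$ with the squares of the above commutator relations attached. At a vertex $z\ne1$, the edges that decrease word length are labelled by pairwise crossing walls. Choose one of these descending edges at each $z$; the chosen edges form a maximal tree. Call $z$ \emph{special} if two of its descending walls lie in one $O'\in\CO$. By \eqref{eq-star} all of them then do, so the highest vertex of a square of $Y$ is never special. At a vertex which is not special, the squares through the chosen edge express the other descending edges in terms of lower edges. The remaining squares with that highest vertex are redundant, since three descending edges span a cube with all its faces in $Y$. Hence $\pi_1(Y)$ is free on the unchosen descending edges at special vertices.

In the same way, the Cayley graph of a coset of $\BZ^{O'}$ has a basis of loops indexed by the unchosen descending edges at those vertices which have at least two descending edges in the coset. Each special vertex occurs in this way for exactly one coset. Each such loop uses its own edge once, and otherwise only a chosen edge and lower edges. So all these loops together form another basis of $\pi_1(Y)$. The cover of the presentation complex of $V_X$ corresponding to $K$ is obtained from $Y$ by attaching $2$-cells inside the cosets, and the claim follows.

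Let $G$ be the image of $A_0$ in $V_X\rtimes W_0$. By Lemma \ref{lem-raag}, $G/(G\cap K)$ is normally poly-free. For a coset $zV_O$ in $V_X\rtimes W_0$ put $H_z=G\cap zK_Oz^{-1}$. By the claim and the Kurosh theorem, $G\cap K$ is the free product of a free group and of the $H_z$, one for each $(G\cap K)$-orbit of cosets. The stabilizer $G\cap zV_Oz^{-1}$ of the coset lies in the image of $P$. So $g\mapsto\omega(z^{-1}gz)$ sends it into the base group $A_{st}^{W_{st}}$, which has a normal series with free factors, say of length $n$. Pull this series back for one coset in each $G$-orbit and transport it by $G$. We get a $G$-equivariant family of normal series $H_z=H_z^0\ge\dots\ge H_z^n$ with free factors, where $H_z^n\le z(\ker\omega)z^{-1}$.

Let $L_i$ be generated by all the $H_z^i$. It is normal in $G$. The group $(G\cap K)/L_0$ is free, and so is $L_i/L_{i+1}$ by the Kurosh theorem again. Thus $G/L_n$ is normally poly-free. Finally $L_n$ dies under $V_X\to V_O\xrightarrow{\omega}A_{st}\wr W_{st}$. For $z\in V_X$ this is clear for $H_z^n$. For the other $z$, the group $H_z$ is conjugate in $V_X$ into $[V_{O'},V_{O'}]$ for some $O'\ne O$, and $V_{O'}$ has cyclic image in $V_O$. So the kernel of $A_0\to G/L_n$ satisfies (c).
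\end{proof}

\section{Dihedral Artin groups}

We call the elements $g\in A$ \emph{chambers}, the cosets $g\langle s\rangle$ \emph{panels}, and the cosets $gA_{st}$ \emph{residues}. The wall of $g\langle s\rangle$ is $\bar gs\bar g^{-1}$, and is said to be \emph{adjacent} to $g$. The pencil of $gA_{st}$ is $\bar gO_{st}\bar g^{-1}$, and is said to be a pencil \emph{at} $g$. For a residue $R$, let $\Lambda_R$ be the graph whose vertices are the panels in $R$ and whose edges are the chambers in $R$. A \emph{cycle} in $R$ is an embedded cycle of $\Lambda_R$.

A \emph{syllable} is a nontrivial power of some $x_r$. An expression of an element of $\CA$ with the least number of syllables is unique up to swapping neighbouring syllables that commute \cite{Gr90}. Let $\lambda$ be this least number. A wall $r$ is \emph{exposed} if such an expression can end in a power of $x_r$. We write $\lambda(g)=\lambda(\xi(g))$, and $E(g)$ for the set of walls exposed in $\xi(g)$. The walls of $E(g)$ cross pairwise.

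Let $R$ be a residue with pencil $O$ and label $m$. There is a unique $h=h_R\in\CA$, with no exposed wall in $O$, such that
$$\xi(g)=h\prod_{r\in O}x_r^{k_r(g)}\qquad(g\in R).$$
Put $\supp(g)=\{r\in O: k_r(g)\ne0\}=E(g)\cap O$. Then $\lambda(g)=\lambda(h)+|\supp(g)|$, and
\begin{equation}\label{eq-exposed}
E(g)\setminus O=\{\text{walls exposed in $h$ which cross every wall of }\supp(g)\}.
\end{equation}
On a panel $p\subset R$ with wall $r$, the function $k_r$ is injective and the other coordinates are constant. Let $\supp(p)$ be the set of walls other than $r$ with nonzero coordinate. If $p$ lies on a cycle, then one of its two chambers on the cycle has support $\supp(p)\cup\{r\}$.

Assume $m\ge3$. Through the map to $W$, each chamber of $R$ lies over a sector of $O$ and each panel over a ray. Let $\Delta=sts\cdots$ have $m$ letters. Right multiplication by $\Delta$ acts freely on $\Lambda_R$. It adds $1$ to every coordinate of a chamber, and takes a panel to a panel over the opposite ray. Chambers or panels in the same $\langle\Delta\rangle$-orbit are called \emph{parallel}.

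The graph $\CF=\Lambda_R/\langle\Delta\rangle$ has a well-known description, compare \cite{BM00,Be99}. The edge $g$ lies on two $m$-gons, namely $g,gs,gst,\dots$ and $g,gt,gts,\dots$, which run through it in opposite directions. By Garside's normal form, each coset of $\langle\Delta\rangle$ in $A_{st}$ is represented by a unique positive word with no alternating subword of length $m$. This says that the incidence graph of edges and $m$-gons is a tree. So $\CF$ is the $1$-skeleton of a tessellation of the hyperbolic plane by coherently oriented ideal $m$-gons, and the covering $\Lambda_R\to\CF$ has monodromy $\Delta$ around each of them. For $R=A_{st}$, the \emph{depth} of a chamber is its distance from the chamber $1$ in the incidence tree.

\begin{lem}\label{lem-farey}
Let $m\ge3$.
\begin{enumerate}
\item[(a)] Every cycle contains two distinct parallel panels. Their supports cover all walls of $O$ except their own. Hence every cycle contains a chamber $g$ with $|\supp(g)|>m/2$.
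\item[(b)] Suppose $g$ lies on a cycle and is parallel to no other chamber of it. Then every vertex of one of the two $m$-gons through $g$ is the image of a panel of the cycle.
\item[(c)] Every $g\in A_{st}$ lies in a panel of $A_{st}$ containing at most one other chamber whose depth is at most that of $g$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) An embedded cycle of $\CF$ encloses $d\ge1$ polygons, so it has monodromy $\Delta^{\pm d}$ and does not lift to a cycle. The coordinates of two distinct parallel panels differ by a nonzero constant, which gives the rest.

(b) The image of the remainder of the cycle contains an embedded path joining the ends of $g$ and avoiding $g$. It stays on one side of $g$, and so passes through all vertices of the polygon on that side.

(c) Distinct chambers of a panel give distinct edges of $\CF$. The claim is clear at depth $0$. Otherwise $g$ lies on a polygon which has an edge $e$ of smaller depth. At an end of $g$ not on $e$, every edge is deeper than $g$ except for the two edges of that polygon.
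\end{proof}

\begin{lem}\label{lem-three}
Let $m=3$, and consider a cycle all of whose chambers have support of size at most $2$. Then any of its chambers with support of size $2$ is adjacent to both walls of the support, and every wall of $O$ lies in the support of such a chamber.
\end{lem}

\begin{proof}
Every panel of the cycle has support of size at most $1$, which gives the first claim. By Lemma \ref{lem-farey}(a), each $r\in O$ lies in the support of some chamber of the cycle. That chamber lies in a panel of the cycle with a wall $r'\ne r$, and this panel contains a chamber of the cycle with support $\{r,r'\}$.
\end{proof}

The following proposition is the key to the triangles $(2,3,m)$.

\begin{prop}\label{prop-forest}
If $O$ is big, then every cycle in $R$ contains a chamber $g$ such that $|\supp(g)|\ge3$ and all exposed walls adjacent to $g$ lie in $O$.
\end{prop}

\begin{proof}
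Suppose not. Let $J\subset\BZ/2m$ be the set of centres of the sides of $O$ that are exposed in $h$. By Lemma \ref{lem-sides}, distinct elements of $J$ are at distance $1$, $2$ or $4$.

Let $p$ be a panel of the cycle over ray $j$ with $|\supp(p)|\ge2$. One of its chambers on the cycle has support of size at least $3$, hence an exposed adjacent wall outside $O$. By Lemma \ref{lem-generator} and \eqref{eq-exposed} this wall is a side, and
\begin{equation}\label{eq-panel}
\supp(p)\subset\{c-2,\dots,c+2\}\quad\text{for some }c\in J\cap\{j-1,j,j+1\}.
\end{equation}
In particular every panel of the cycle has support of size at most $4$.

Let $p,p'$ be any two distinct parallel panels of the cycle, on line $j$. Their supports cover $m-1\ge6$ lines, so \eqref{eq-panel} applies to both. This forces $m=7$. It also forces the centre for one of them to be the ray preceding its own, and the centre for the other to be the ray following its own. If $p,p'$ were over opposite rays, these centres would be at distance $5$. Therefore
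\begin{equation}\label{eq-parallel}
\text{$p$ and $p'$ lie over the same ray $j$, and $j\pm1\in J$.}
\end{equation}

Fix such a pair, and number the rays so that $j=1$, with centre $0$ for $p$ and centre $2$ for $p'$. Then $J\subset\{-2,0,1,2,4\}$, and $J$ does not contain both $-2$ and $4$. Reflecting the numbering and exchanging $p,p'$ if necessary, assume $J\subset\{0,1,2,4\}$. We have $p'=p\Delta^n$ with $n\ne0$ even. By \eqref{eq-panel}, $k_3=k_4=0$ on $p$, and so
$$k_3=k_4=n,\quad k_5=k_6=0\qquad\text{on }p'.$$

Let $g$ be either of the two chambers of the cycle in $p'$. Its other panel has lines $3$ and $4$ in its support, so by \eqref{eq-panel} it lies over ray $2$ and not over ray $0$. Since $3\notin J$, \eqref{eq-parallel} shows that this panel is parallel to no other panel of the cycle. Hence Lemma \ref{lem-farey}(b) applies to $g$. It gives $\varepsilon=\pm1$ with the following property: the panel over ray $5$, reached from $g$ by crossing the lines $2,3,4$ each with exponent $\varepsilon$, is parallel to a panel $q$ of the cycle. On $q$ we have
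$$k_3=k_4,\qquad k_4-k_6=n+\varepsilon\ne0,\qquad k_1-k_0=k_1(g)-k_0(g).$$
If $|\supp(q)|\le1$, then $\supp(q)=\{6\}$. Otherwise \eqref{eq-panel} applies, and since $q$ lies over ray $5$ or $-2$ the centre is $4$. In both cases $k_0=k_1=0$ on $q$. Thus $k_1(g)=k_0(g)$ for both choices of $g$. This is impossible, since on $p'$ the function $k_0$ is constant and $k_1$ is injective.
\end{proof}

\section{Two-dimensional Artin groups}\label{sec-main}

Let $N$ be as in Proposition \ref{prop-quot}. In this section we prove that $N$ is free. Every residue embeds in $A/N$, so a well-order on $A/N$ orders the chambers of each residue. Given such a well-order and a chamber $g$, let $C(g)$ be the subgraph of $\Gamma$ formed by the edges $st$ for which $g$ is the last chamber of some cycle in $gA_{st}$.

\begin{lem}\label{lem-morse}
If every $C(g)$ is a forest, then $N$ is free.
\end{lem}

\begin{proof}
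The Deligne complex $D$ is the order complex of the poset of chambers, panels and residues. It is simply connected \cite{CD95}, and $N$ acts freely on it by Proposition \ref{prop-quot}(a) and (b). So $N=\pi_1(N\backslash D)$. The space $N\backslash D$ is the incidence graph of the orbits of chambers and panels, with a cone attached along an embedded copy of $\Lambda_R$ for each orbit of residues.

For each $g\in A/N$ and each edge $st$ of $C(g)$, choose a cycle in $gA_{st}$ whose last chamber is $g$. By induction along the well-order, the chosen cycles in $R$ normally generate $\pi_1(\Lambda_R)$. So we may replace the cones by $2$-cells attached along the chosen cycles.

Next extend $C(g)$ to an abstract tree with vertex set $S$, and replace the star joining $g$ to its panels by this tree. This does not change the fundamental group. The $2$-cell of $(g,st)$ now runs once over the edge $st$ of the tree of $g$, and otherwise over trees of earlier chambers. Hence the complex is built from a graph by a well-ordered sequence of elementary expansions, and its fundamental group is free.
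\end{proof}

We now define the order. Let $T(g)=\{s\in S:\bar gs\bar g^{-1}\in E(g)\}$, which spans a clique of $\Gamma$. To avoid confusion with cycles in residues, we call an embedded cycle of $\Gamma$ a \emph{circuit}.
\begin{itemize}
\item A chamber $g$ is \emph{heavy} for a big pencil $O$ if $|E(g)\cap O|\ge4$. By Corollary \ref{cor-clique}, $O$ is then unique. Put $f(g)=\lambda(g)-|E(g)\cap O|+3$ in this case, and $f(g)=\lambda(g)$ if $g$ is not heavy.
\item It is \emph{loose} if there is a big pencil $O$ at $g$ with $|E(g)\cap O|\ge3$ which contains all exposed walls adjacent to $g$. By Lemma \ref{lem-two}(b), $O$ is then unique.
\item It is \emph{late} if it is loose, or heavy for a pencil which is not at $g$.
\item It is \emph{critical} if $T(g)$ contains a circuit with all labels at most $3$.
\end{itemize}

We also need a function $\tau$ to break ties. For each big pencil $O$ fix $g_O\in A$ with $O=\bar g_OO_{st}\bar g_O^{-1}$, and put $\rho_O(g)=\rho_{st}(g_O^{-1}g)$. If $g$ is heavy for a pencil $O$ at $g$, let $\tau(g)$ be the depth of $\rho_O(g)$. Otherwise let $\tau(g)$ be the sum of the weights of the syllables of $\xi(g)$. Here the \emph{weight} of a syllable is the number of syllables that come before it in every shortest expression.

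Order the chambers lexicographically by the following criteria:
\begin{center}
smaller $f$; \quad not late before late; \quad smaller $\lambda$;\\
critical before not critical; \quad smaller $\tau$.
\end{center}
By Proposition \ref{prop-quot} and \eqref{eq-rho}, all of these depend only on the image in $A/N$. Break the remaining ties so as to obtain a well-order $\prec$ on $A/N$. We will show that every $C(g)$ is a forest.

\begin{lem}\label{lem-descent}
If $g$ is loose, then $C(g)$ has at most one edge. Otherwise every edge of $C(g)$ has both ends in $T(g)$.
\end{lem}

\begin{proof}
If $s$ is an end of an edge of $C(g)$, then $g'=gs^k\prec g$ for some $k$. It suffices to show that if $s\notin T(g)$, then $g$ is loose and its pencil contains the wall $r=\bar gs\bar g^{-1}$.

We have $\lambda(g')=\lambda(g)+1$ and $E(g')\subset E(g)\cup\{r\}$. Hence $f(g')\ge f(g)$, with equality only if $g'$ is heavy for a pencil $O$ containing $r$. Since $g'\prec g$, equality holds, $g$ is late and $g'$ is not. So $O$ is at $g'$. As $r\in O$, it is also at $g$, and $|E(g)\cap O|\ge3$. By Corollary \ref{cor-clique}, $g$ is not heavy for any other pencil. So $g$ is loose, and its pencil is $O$ by Lemma \ref{lem-two}(b).
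\end{proof}

For the next two lemmas, suppose that $C(g)$ contains a circuit. Then $g$ is not loose, and the circuit lies in $T=T(g)$. To lighten the notation we conjugate all walls by $\bar g^{-1}$, so that the walls adjacent to $g$ are the generators. Accordingly we write $\bar y$ for the image of $g^{-1}y$ in $W$.

\begin{lem}\label{lem-large}
Every label on the circuit is at most $3$.
\end{lem}

\begin{proof}
Let $st$ be an edge of the circuit with label $m\ge4$. Take a cycle in $R=gA_{st}$ with last chamber $g$. By Corollary \ref{cor-clique}, a chamber $y\in R$ with $|\supp(y)|\ge3$ is heavy for no pencil other than $O_{st}$. Hence $f(y)\ge\lambda(h_R)+3$, with equality if $m\ge7$. The other chambers of $R$ have $f\le\lambda(h_R)+2$. By Lemma \ref{lem-farey}(a) it follows that $|\supp(g)|\ge3$.

If $m\ge7$, then $g$ is not late. But by Proposition \ref{prop-forest} the cycle contains a loose chamber with the same value of $f$, and this chamber comes after $g$.

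So $m\le6$. By Lemma \ref{lem-generator}, each $u\in T\setminus\{s,t\}$ commutes with one of $s,t$, has a label at least $4$ with the other, and crosses exactly three walls of $O_{st}$. These three walls form $\supp(g)$, and the middle one commutes with $u$. So all such $u$ commute with the same generator, say $s$. As $T$ is a clique, $T=\{s,t,u\}$. Then $tu$ is an edge of the circuit with label at least $4$, so $|E(g)\cap O_{tu}|\ge3$ as well. This contradicts Lemma \ref{lem-two}(b).
\end{proof}

\begin{lem}\label{lem-small}
The labels on the circuit cannot all be at most $3$.
\end{lem}

\begin{proof}
Suppose they are, so that $g$ is critical. A \emph{square} is a clique $\{a,b,r,d\}$ with
$$m_{ab}=m_{rd}=2,\qquad m_{br}=m_{da}=3 .$$
Its diagonals $ar$ and $bd$ have labels at least $7$. When $m_{ab}=2$, $m_{br}=3$ and $m_{ar}<\infty$, we number $O_{ar}$ so that the sector of the identity lies between the rays $0$ and $1$, with $a$ as line $0$ and $r$ as line $1$. Then $ara$ and $rar$ are the lines $-1$ and $2$. In a square, $ada,b,d,rbr$ are long sides with centres $-1,0,1,2$.

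Let $st$ be an edge of $C(g)$ labelled $3$, with a cycle in $R=gA_{st}$ whose last chamber is $g$, and put $c=sts$. If $c\in E(g)$, then by Lemma \ref{lem-generator} every other vertex of $T$ commutes with $s$ or $t$. Since $g$ is critical, $T$ is then a square.

Suppose $c\notin E(g)$. A chamber of $R$ with full support is not heavy, by Corollary \ref{cor-clique}, so it comes after $g$. By Lemma \ref{lem-three}, the cycle contains a chamber $y$ whose support consists of $c$ and one of $s,t$, and we have $s,t\in T(y)$. Call any such $y$ a \emph{witness} for $st$. Since $\lambda(y)=\lambda(g)$, $y\prec g$ and $g$ is not loose,
\begin{equation}\label{eq-witness}
\text{$y$ is heavy, or else neither $y$ nor $g$ is heavy, $y$ is critical and $\tau(y)\le\tau(g)$.}
\end{equation}
By \eqref{eq-exposed}, the walls of $(E(g)\cup E(y))\setminus O_{st}$ cross pairwise.

\textbf{Step 1.} \emph{If a witness $y$ for $st$ is heavy, then $T$ is a square $\{a,b,r,d\}$ with $\{b,r\}=\{s,t\}$, named so that $y$ is heavy for $O_{ar}$, $\supp(y)=\{c,r\}$, $|E(y)\cap O_{ar}|=4$ and $rar\in E(g)$.}

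Let $y$ be heavy for $O$. By Corollary \ref{cor-clique}, one wall of $\supp(y)$ lies in $O$ and the other is a long side. A long side with centre $0$ meets line $0$ in a pencil with label $2$, the lines $\pm1$ in pencils with label $3$, and the lines $\pm2$ in conjugates of $O$. (For the last case, conjugation by $br$ takes $b,rar$ to $r,a$.) So there are generators $a,b,r$ with $m_{ab}=2$ and $m_{br}=3$, and $w\in W$, such that $wOw^{-1}=O_{ar}$ and $wO_{st}w^{-1}=O_{br}$. By \eqref{eq-normalizer}, $\{b,r\}=\{s,t\}$ and $w\in W_{br}$. Replacing $w$ by $rw$ if necessary, $w\in\{1,b,br\}$.

Since $g$ is critical, there is some $v\in T\setminus\{a,b,r\}$. It crosses the at least three walls of $E(y)\cap O$ outside $O_{st}$. So $w\alpha_v$ crosses three walls of $O_{ar}$, and by Lemma \ref{lem-many}(b) it does not involve $\alpha_b$. This excludes $w=br$. If $w=b$, it gives $m_{vb}=2$, so that $w\alpha_v=\alpha_v$ and $m_{va}=\infty$, against Lemma \ref{lem-generator}. Therefore $w=1$, $O=O_{ar}$ and $\supp(y)=\{c,r\}$.

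Now $v$ also crosses $r$, so it is a long side. It does not commute with $a$, because $b$ does. Hence $m_{vr}=2$ and $m_{va}=3$. There is only one such vertex $v=d$ in $T$, and since $g$ is critical, $T=\{a,b,r,d\}$. The walls of $E(y)\cap O$ cross both $c$ and $d$, so they are the lines $0,1,2,3$. Line $2$ crosses $b$ and $r$, so it lies in $E(g)$ by \eqref{eq-exposed}.

\textbf{Step 2.} \emph{$T$ contains a square whose two edges labelled $3$ belong to $C(g)$.}

This is clear if $T$ is a square, so assume it is not. Then every edge $st$ of $C(g)$ labelled $3$ has a witness $y$, which is not heavy by Step 1. For $v\in T$ let $\mu(v)$ be the weight of the last $x_v$-syllable of $\xi(g)$, and let $\mu(c)$ be the weight of the last $x_c$-syllable of $\xi(y)$. Both $\xi(g)$ and $\xi(y)$ are obtained by appending two commuting syllables to $h_R$, and they have one of the two walls in common. So $\tau(y)\le\tau(g)$ gives $\mu(c)\le\max\{\mu(s),\mu(t)\}$. If $v\in T\setminus\{s,t\}$ commutes with neither $s$ nor $t$, then $v$ is exposed in $h_R$ and does not cross $c$, so $\mu(v)<\mu(c)$.

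Choose $u\in T$ with $\mu(u)$ maximal, and let $u'$ be the vertex of $T$ with $m_{uu'}=2$, if there is one. We have shown that every edge of $C(g)$ labelled $3$ contains $u$ or $u'$. Take a vertex $v\ne u,u'$ of the circuit. Its two edges on the circuit are not both labelled $2$. They are not both labelled $3$ either, as there is no triangle $(2,3,3)$. So one is labelled $3$ and leads to $u$ or $u'$, and the other is labelled $2$ and leads to a vertex $v'\ne u,u'$. The same applies to $v'$, whose edge labelled $3$ must lead to the other one of $u,u'$. Thus $\{u,u',v,v'\}$ is the required square.

\textbf{Step 3.} \emph{The chamber $g$ is heavy for the pencil of a diagonal of this square.}

Name the square $\{a,b,r,d\}$. We first show that $E(g)$ contains one of $rbr$, $rar$, $bdb$. Assume $rbr\notin E(g)$ and let $y$ be a witness for $br$. If $y$ is heavy, Step 1 gives the claim. Otherwise $y$ is critical by \eqref{eq-witness}. Using the symmetry $(a,r)\leftrightarrow(d,b)$ we may assume $\bar y\in\{r,rb\}$.

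Let $v\in T(y)\setminus\{a,b,r\}$. The wall $\bar y\alpha_v$ crosses $a$, and it equals or crosses $d$. Since $v$ and $b$ are joined by an edge, $m_{va}\ne2$. If $\bar y\alpha_v$ involved $\alpha_r$, we would get
$$B(\bar y\alpha_v,\alpha_a)\le-\cos(\pi/m_{va})-\cos(\pi/m_{ar})<-1 .$$
So it does not, which means that $\bar y=r$ and $m_{vr}=2$. Then $v=d$. As $y$ is critical, it follows that $\bar y=r$ and $T(y)=\{a,b,r,d\}$. Hence $rar\in E(y)$, and so $rar\in E(g)$ by \eqref{eq-exposed}.

In the same way the edge $da$ shows that $E(g)$ contains one of $ada$, $ara$, $dbd$. Now $rbr$ does not cross $ada$ by Lemma \ref{lem-sides}. By Lemma \ref{lem-generator}, applied to both diagonals, $rbr$ crosses neither $ara$ nor $dbd$, and $ada$ crosses neither $rar$ nor $bdb$. By Lemma \ref{lem-two}(a), $rar$ does not cross $dbd$, and $bdb$ does not cross $ara$. So $E(g)$ contains $\{rar,ara\}$ or $\{bdb,dbd\}$, which proves Step 3.

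\textbf{Step 4.} We may assume that $g$ is heavy for $O=O_{ar}$. By Corollary \ref{cor-clique},
$$E(g)=\{b,\ d,\ ara,\ a,\ r,\ rar\},$$
and $g$ is not late. Consider a cycle in $gA_{br}$ with last chamber $g$, and put $c=rbr$. Let $y$ be a chamber on it with support of size $2$. Either $\supp(y)=\{b,r\}$ and $E(y)=E(g)$, or $y$ is a witness. In the second case $y$ is heavy by \eqref{eq-witness}. Since $bdb\notin E(g)$, Step 1 shows that it is heavy for $O$ and has support $\{c,r\}$. In both cases $f(y)=f(g)$ and $\lambda(y)=\lambda(g)$. Hence $y$ is not late, so $O$ is at $y$, and $\tau(y)\le\tau(g)$. By \eqref{eq-normalizer} we have $\bar y\in W_{ar}\cap W_{br}=\{1,r\}$. By Lemma \ref{lem-three}, $\bar y=1$ in the first case and $\bar y=r$ in the second.

Let $y'$ be the other chamber of the cycle in the panel $y\langle r\rangle$. Then $\bar y'=\bar y$, for otherwise the next panel would contain a chamber of the cycle with both $b$ and $c$ in its support. Apply this to $g$ and to a witness. We get four chambers of the cycle with distinct values of $k_r$, two of each parity. At least three of them, including $g$, have $k_r\ne0$, and thus support of size $2$.

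For each such $y$, the elements $x(y)$ and $x(gr^n)$ with $n=k_r(y)-k_r(g)$ have the same image in $V_O$. So $\rho_O(y)=\rho_O(g)r^n$ by \eqref{eq-rho}. Hence the panel $\rho_O(g)\langle r\rangle$ of $A_{ar}$ contains two other chambers whose depth is at most that of $\rho_O(g)$. The edge $da$ gives the same conclusion for the panel $\rho_O(g)\langle a\rangle$. This contradicts Lemma \ref{lem-farey}(c).
\end{proof}

\textbf{Proof of Theorem A.} By Lemmas \ref{lem-descent}, \ref{lem-large} and \ref{lem-small}, every $C(g)$ is a forest. So $N$ is free by Lemma \ref{lem-morse}. By Proposition \ref{prop-quot}, $A/N$ has a normally poly-free subgroup of finite index, and its preimage in $A$ is normally poly-free. For the last assertion, a triangle $(2,3,6)$ would give a subgroup $\BZ^2$ of the Coxeter group. \qed

\smallskip
\textbf{Proof of Theorem B.} Wu and Ye \cite{WY23} proved this for all triangles whose labels are not $(2,3,2k+1)$ with $k\ge3$. Theorem A covers the remaining triangles, and all graphs without a triangle. \qed

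\smallskip
\textbf{Proof of Theorem C.} Normally poly-free groups satisfy FJCw \cite[Theorem A]{BKW21}, and FJCw passes from a subgroup of finite index to the whole group (see \cite[Section 1]{BKW21}). Now apply Theorem A. \qed

\end{document}
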